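\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{lemma}{{\sc Lemma}}
\newtheorem{prop}{{\sc Proposition}}
\newtheorem{theorem}{{\sc Theorem}}
\newtheorem{cor}{{\sc Corollary}}
\newtheorem{defn}{{\sc Definition}}
\newtheorem{fact}{{\sc Fact}}
\newenvironment{proof}{\noindent{\bf Proof:}\enspace}{\hfill$\blacksquare$\vspace{10pt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\head}[1]{\medskip\noindent{\sc #1}}

\begin{document}

\title{{\sc Roberts' Theorem on Linear Domains: \\ A Decomposition Approach}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study dominant strategy implementation with transfers when there are finitely many alternatives and the valuations of all agents lie in a common linear space, of any dimension. If every valuation in this space is admissible, then every implementable social choice function is, up to ties, a finite sum of affine maximizers and binary threshold rules. Roberts' conclusion holds on such a domain if and only if the alternatives, viewed as vectors of attributes, contain no parallelogram. In particular, two generic dimensions suffice for Roberts' theorem, however many alternatives there are. The decomposition holds locally on every open domain, and it yields a functional form on compact subdomains of every convex domain. We allow any number of agents and do not assume neutrality, non-imposition or continuity.
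\end{abstract}

\section{Introduction}

With transfers and quasi-linear utilities, a planner can implement any {\em affine maximizer} in dominant strategies. Such a rule maximizes a weighted sum of the agents' values, less a constant for each alternative. Roberts \cite{R} proved that nothing else is implementable if every vector of values is admissible and the range has at least three alternatives.

For restricted domains there are general tests of implementability: cycle monotonicity \cite{Ro} and, on convex domains, weak monotonicity \cite{B,SY}. These tests do not say what the implementable rules are. Mishra and Sen \cite{MS} therefore ask which subdomains admit a functional form, and they study neutral rules on products of open intervals. Other extensions of Roberts' theorem treat rich spaces of continuous valuations \cite{CMT}, or private goods under an independence or non-bossiness condition \cite{LMN,NS}.

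In these extensions the values of different outcomes can be varied separately, at least locally. In many applications they cannot. A town that decides on $d$ projects has $2^d$ alternatives, while a resident with additive values has $d$ parameters. Roberts' conclusion fails here, since each project can be decided with its own weights. This leads to the following question.

\medskip
\noindent{\em What are the implementable rules when types have fewer dimensions than there are alternatives?}
\medskip

The closest earlier results concern two agents with additive values who divide a set of tasks. Christodoulou, Koutsoupias and Vidali \cite{CKV} show that a decisive rule splits the tasks into groups, each allocated by an affine maximizer or a threshold rule. Dobzinski and Sundararajan \cite{DS} treat rules with a bounded approximation ratio. Two-agent characterizations of this kind underlie the proof of the Nisan--Ronen conjecture \cite{CKK}, whose randomized version has also been settled recently \cite{ACKKS,Li,WXZ}. Marchant and Mishra \cite{MM} treat any number of agents but only two alternatives.

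\subsection{Our Contribution}

We answer the question whenever the agents' valuations span the same linear space. An alternative is then a vector of attributes, so rules can be added as vector-valued functions. There are three main results.

First, if the type space is the whole linear space, every implementable rule is a finite sum of affine maximizers and binary threshold rules (Theorem \ref{th:main}). Different summands may weight the agents differently. Conversely, every such sum with values in the set of alternatives is implementable when ties are broken consistently.

Second, we determine exactly when Roberts' conclusion survives. The only obstruction is a parallelogram of alternatives (Theorem \ref{th:par}). Roberts' theorem is the case of a simplex. The same conclusion holds for a generic two-dimensional space of valuations, so the full dimension of Roberts' domain is not needed.

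Third, the decomposition holds near every profile of every open domain (Theorem \ref{th:local}). On compact subdomains of a convex domain, every implementable rule is a sum of affine maximizers and of terms that depend only on pairwise value differences (Theorem \ref{th:convex}).

The proof has three steps.
\begin{itemize}
\item[S1] We shift the types of all agents by the same vector. The response of the rule is the gradient of a convex function, the {\em induced welfare function}.
\item[S2] Each kink of this function carries a vector of weights on the agents. Kinks that meet have the same weights, unless the tied alternatives form a parallelogram. This gives the decomposition on some small open set.
\item[S3] Certain line integrals of the welfare function are invariant under changes in one agent's type. This carries the decomposition from the small set to the whole domain.
\end{itemize}
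The polyhedral description of choice regions is familiar from \cite{V,BK}, and potentials are used to study Roberts' theorem in \cite{JMM}. The rigidity of three-way ties in S2 is also at the core of the two-agent results above. The integration in S3 is modeled on John's differential equation for line integrals \cite{J}.

\section{Affine Maximizers and Binary Rules}

Let $N=\{1,\ldots,n\}$ be the set of agents and $A\subset\R^d$ a finite set of at least two alternatives. Agent $i$ has a type $t_i\in T_i\subseteq\R^d$ and value $t_i\cdot a$ for alternative $a$. The domain is $T=T_1\times\cdots\times T_n$. It is {\bf linear} if every $T_i=\R^d$, {\bf open} if every $T_i$ is open, and {\bf convex} if every $T_i$ is open and convex.

Any linear space of valuations that distinguishes the alternatives fits this model. Choose a basis $\phi^1,\ldots,\phi^d$ and identify $a$ with $(\phi^1(a),\ldots,\phi^d(a))$. The domains of \cite{R} and \cite{MS} arise when $A$ consists of the unit vectors. Additive values for $d$ projects correspond to $A=\{0,1\}^d$.

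Let $\Delta=\{\lambda\in\R^n_+:\sum_i\lambda_i=1\}$. For a profile $t$, weights $\lambda\in\Delta$ and vectors $\theta,x\in\R^d$, we write
\[
\lambda t=\sum_i\lambda_it_i\in\R^d,\qquad \theta t=(\theta\cdot t_1,\ldots,\theta\cdot t_n)\in\R^n,\qquad t+x=(t_1+x,\ldots,t_n+x).
\]
We also write $\|s-t\|=\max_i|s_i-t_i|$ and $z^+=\max(z,0)$. A function is {\em polyhedral} if it is the maximum of finitely many affine functions, and $\partial$ denotes the subdifferential.

\begin{defn}
A social choice function $f:T\to A$ is {\bf implementable} if there are payments $p_i:T\to\R$ such that, for all $i$, $t$ and $s_i$,
\[
t_i\cdot f(t)+p_i(t)\ge t_i\cdot f(s_i,t_{-i})+p_i(s_i,t_{-i}).
\]
\end{defn}
If $f$ is implementable, then $f(\cdot,t_{-i})$ is a selection of subgradients of agent $i$'s convex indirect utility. In particular,
\begin{equation}\label{eq:mon}
(s_i-t_i)\cdot\big(f(s_i,t_{-i})-f(t)\big)\ge0.
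\end{equation}

\begin{defn}
A map $g:T\to\R^d$ is an {\bf affine maximizer} if there are $\lambda\in\Delta$, a finite set $B\subset\R^d$ and $\kappa:B\to\R$ such that $g(t)\in\arg\max_{b\in B}[b\cdot\lambda t-\kappa(b)]$ for all $t$.
\end{defn}
Equivalently, $g$ has finite range and $g(t)\in\partial\Phi(\lambda t)$ for some polyhedral $\Phi$. Given $\Phi$, take $B$ to be the range of $g$ and $\kappa$ the convex conjugate of $\Phi$.

\begin{defn}
An {\bf aggregator} is a nondecreasing $h:\R^n\to\R$ with $h(\delta+(\tau,\ldots,\tau))=h(\delta)+\tau$ for all $\delta$ and $\tau$. Given $\theta\ne0$, the {\bf binary rule} $(\theta,h)$ chooses $\theta$ if $h(\theta t)>0$ and $0$ if $h(\theta t)<0$.
\end{defn}
The minimum, the median and the weighted averages are aggregators.

\subsection{Non-Affine-Maximizers in Linear Domains: An Example}\label{sec:ex}

Suppose $n\ge2$ and $A$ contains a {\em parallelogram} $a,a+\theta,a+\eta,a+\theta+\eta$, where $\theta$ and $\eta$ are linearly independent. On the linear domain let
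\[
f(t)=a+\theta\,{\bf 1}[\theta\cdot t_1>0]+\eta\,{\bf 1}[\eta\cdot t_2>0].
\]
This rule is implementable with zero payments. An affine maximizer with weights $\lambda$ is constant on $\{t:\lambda t=y\}$ for almost every $y$. On this set $t_1$ is arbitrary unless $\lambda_1=1$, and $t_2$ is arbitrary unless $\lambda_2=1$. Hence $f$ is not an affine maximizer.

\subsection{Decomposability}

\begin{defn}
A social choice function $f$ is {\bf decomposable} on $O\subseteq T$ if there are a finite set $\Lambda\subset\Delta$, polyhedral functions $\Phi_\lambda$ and binary rules $(\theta_k,h_k)$, $k=1,\ldots,K$, such that $f(t)\in\partial_xV(t,0)$ for all $t\in O$, where
\begin{equation}\label{eq:V}
V(t,x)=\sum_{\lambda\in\Lambda}\Phi_\lambda(\lambda t+x)+\sum_{k=1}^K\big(h_k(\theta_kt)+\theta_k\cdot x\big)^+.
\end{equation}
\end{defn}
We call the summands {\em components}. Outside a closed set of measure zero no component has a tie, and the definition says that
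\[
f(t)=\sum_{\lambda\in\Lambda}\nabla\Phi_\lambda(\lambda t)+\sum_{k=1}^K\theta_k\,{\bf 1}[h_k(\theta_kt)>0].
\]
At a tie, a component contributes a point in the convex hull of its tied choices. The choices of a single component need not belong to $A$.

\section{An Induced Welfare Function}

Fix an implementable $f$ on a convex domain. Let $\Theta$ contain exactly one nonzero vector from each line spanned by a difference of two alternatives. Call $u\in\R^d$ {\em generic} if $u\cdot\theta\ne0$ for all $\theta\in\Theta$. A generic vector ranks the alternatives strictly. The first lemma takes the place of Roberts' positive association of differences.

\begin{lemma}\label{lem:pad}
For every generic $u$ there is $c>0$ such that, whenever $\|s-t\|\le\eta$ and the three profiles below lie in $T$,
\[
u\cdot f(t-c\eta u)\le u\cdot f(s)\le u\cdot f(t+c\eta u).
\]
\end{lemma}
\begin{proof}
Choose $c$ so that $cu+z$ ranks the alternatives as $u$ does whenever $|z|\le1$. Move from $s$ to $t+c\eta u$ one agent at a time. Each type changes by $\eta(cu+z)$ for some such $z$, so by (\ref{eq:mon}) the value $u\cdot f$ does not fall. The other inequality is symmetric.
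\end{proof}

Call a profile {\em regular} if $f$ is constant near it. By Lemma \ref{lem:pad}, $u\cdot f(t+\alpha u)$ is nondecreasing in $\alpha$, so it changes only finitely often. By the same lemma, all other points of this line are regular. Hence, for every $t$, the profile $t+x$ is regular for almost every feasible $x$. In particular, $f$ is measurable.

\begin{lemma}\label{lem:U}
For every $t\in T$ there is a unique polyhedral function $U(t,\cdot)$ on $\{x:t+x\in T\}$, with slopes in $A$, such that $U(t,0)=0$ and $f(t+x)\in\partial U(t,x)$ for all $x$.
\end{lemma}
\begin{proof}
Let $f_\epsilon$ be the convolution of $f$ with a product mollifier. For each $t_{-i}$, the map $f(\cdot,t_{-i})$ is almost everywhere the gradient of a convex function. So the Jacobian of $f_\epsilon$ in $t_i$ is symmetric and positive semidefinite. The Jacobian of $x\mapsto f_\epsilon(t+x)$ is the sum of these $n$ matrices. Hence this map is the gradient of a convex function that vanishes at $0$.

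As $\epsilon\to0$, these gradients are bounded and converge to $f(t+x)$ whenever $t+x$ is regular. So the convex functions converge locally uniformly to a convex $U(t,\cdot)$ with gradient $f(t+x)$ almost everywhere. This property determines $U(t,\cdot)$, and $U(t,\cdot)$ is polyhedral because $A$ is finite.

Now fix any $x$ and a generic $u$. For small $\epsilon>0$ the profile $t+x+\epsilon u$ is regular, and its outcome $\nabla U(t,x+\epsilon u)$ lies in $\partial U(t,x)$. By Lemma \ref{lem:pad},
\[
u\cdot f(t+x)\le\max\{u\cdot b:b\in\partial U(t,x)\}.
\]
Generic vectors are dense, so $f(t+x)\in\partial U(t,x)$.
\end{proof}

Uniqueness gives
\begin{equation}\label{eq:shift}
U(t+y,x)=U(t,x+y)-U(t,y).
\end{equation}
We will use the following form of upper semicontinuity. If $U(s,\cdot)$ converges locally uniformly to $U(t,\cdot)$ and $x'\to x$, then eventually every alternative in $\partial U(s,x')$ lies in $\partial U(t,x)$. This holds because $A$ is finite.

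\begin{prop}[Welfare Levels]\label{prop:W}
Let $O=T$ if the domain is linear. Otherwise, let $O$ be a sufficiently small product of open balls around a given profile $t^0$. There are $S\subseteq A$, Lipschitz functions $W_a:O\to\R$ for $a\in S$, and an open set $X\ni0$ such that
\begin{equation}\label{eq:W}
U(t,x)=\max_{a\in S}\,[W_a(t)+a\cdot x]\qquad\forall~t\in O,~x\in X.
\end{equation}
Moreover, if some alternatives all attain this maximum at a common $x\in\R^d$, then they do so at a common $x\in X$. In the linear case $X=\R^d$.
\end{prop}
\begin{proof}
For generic $u$,
\[
U(s,x+\alpha u)-U(s,x)=\int_0^\alpha u\cdot f(s+x+\beta u)\,d\beta.
\]
By Lemma \ref{lem:pad}, this integral differs from the corresponding integral for $t$ by at most $2c\|s-t\|\max_a|u\cdot a|$, whatever $\alpha$ is. Join $0$ to $x$ by $d$ segments parallel to a fixed basis of generic vectors. We get
\begin{equation}\label{eq:lip}
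|U(s,x)-U(t,x)|\le C\|s-t\|.
\end{equation}
In the linear case this holds for all $s,t,x$. Otherwise it holds for $s,t$ near $t^0$ and $x$ near $0$.

In the linear case, (\ref{eq:lip}) shows that the convex hull $P$ of the slopes of $U(t,\cdot)$ does not depend on $t$. Put $S=A\cap P$ and $X=\R^d$.

In the other case put $S=A\cap\partial U(t^0,0)$. Choose $r>0$ so that, for $|x|\le2r$, the bound (\ref{eq:lip}) holds and $U(t^0,x)=\max_{a\in S}a\cdot x$. Let $X=\{x:|x|<r\}$. By upper semicontinuity, all slopes of $U(t,\cdot)$ on $X$ lie in $S$ if $O$ is small.

In both cases define $W_a(t)=\inf_{x\in X}[U(t,x)-a\cdot x]$. This is finite, it is Lipschitz by (\ref{eq:lip}), and it satisfies (\ref{eq:W}).

The last claim needs proof only in the second case, where $W_a(t^0)=0$. The set on which given alternatives attain the maximum is a polyhedron with fixed normals and right-hand sides $W_a(t)-W_b(t)$. By Hoffman's bound \cite{H}, if it is nonempty, it contains a point of norm at most $C'\max_a|W_a(t)|$. This is less than $r$ if $O$ is small.
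\end{proof}

From now on, $U(t,x)$ denotes the right-hand side of (\ref{eq:W}) for all $x\in\R^d$. This is the {\bf induced welfare function}.

We use the standard geometry of polyhedral functions \cite{DRS}. The sets $\partial U(t,x)$, $x\in\R^d$, are the {\em cells} at $t$. They form a polyhedral subdivision of $P=\conv S$ with vertices in $S$. One-dimensional cells are {\em edges}. Each vertex $a$ has a full-dimensional {\em region} of points $x$ on which $U(t,\cdot)$ has slope $a$. The regions of $a$ and $b$ share a {\em wall} of dimension $d-1$ exactly when $[a,b]$ is an edge, and this wall is normal to $a-b$.

\section{Properties of the Induced Welfare Function}

A Lipschitz function is differentiable almost everywhere, and two Lipschitz functions have the same gradient at almost every point where they agree \cite{EG}. We write $\nabla_i$ for the gradient in $t_i$.

\begin{prop}[Weights]\label{prop:weights}
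The following hold for almost every $t\in O$.
\begin{itemize}
\item[a)] Every edge $e=[a,b]$ at $t$ has {\em weights} $\lambda_e(t)\in\Delta$ such that $\nabla_i(W_a-W_b)(t)=\lambda_{e,i}(t)(a-b)$ for all $i$.
\item[b)] Parallel edges of a two-dimensional cell have the same weights. If the cell is not a parallelogram, then all its edges have the same weights.
\end{itemize}
\end{prop}
\begin{proof}
a) Let all $W_a$ be differentiable at $t$, and put $\theta=a-b$ and $w=W_a-W_b$. By Proposition \ref{prop:W} there is $x_0\in X$ with $\partial U(t,x_0)=[a,b]$. Let $x_\pm=x_0\pm\epsilon\theta$ for a small $\epsilon>0$.

For $s$ near $t$, upper semicontinuity gives $\partial U(s,x_+)=\{a\}$ and $\partial U(s,x_-)=\{b\}$. It also gives $f(s+x)\in[a,b]$ for all $x\in[x_-,x_+]$. Hence
\[
w(s)=U(s,x_+)-U(s,x_-)-a\cdot x_++b\cdot x_-=\int_{-\epsilon}^{\epsilon}\theta\cdot f(s+x_0+\alpha\theta)\,d\alpha+\mbox{constant}.
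\]
Move $s_i$ slightly in a direction $v$ with $\theta\cdot v>0$. Each outcome in the integrand changes by a multiple of $\theta$, and by (\ref{eq:mon}) this multiple is nonnegative. So $v\cdot\nabla_iw(t)\ge0$ whenever $v\cdot\theta>0$. It follows that $\nabla_iw(t)=\lambda_i\theta$ with $\lambda_i\ge0$. By (\ref{eq:shift}), $w(t+y)=w(t)+\theta\cdot y$ for small $y$, so $\sum_i\lambda_i=1$.

b) Fix one of the finitely many possible polygons $G$. For an edge $e=[a,b]$ of $G$, write $\theta_e=a-b$ and $w_e=W_a-W_b$. If $G$ is a cell at $t$, there is an $x$ with $w_e(t)=-\theta_e\cdot x$ for all its edges. So every relation $\sum_ec_e\theta_e=0$ gives $\sum_ec_ew_e(t)=0$. Differentiating, at almost every such $t$ we have $\sum_ec_e\lambda_{e,i}(t)\theta_e=0$ for all $i$.

Two parallel edges satisfy a linear relation that is unique up to scale and has no zero coefficient. So do three pairwise nonparallel edges. In both cases the weights must be equal. Finally, a polygon that is not a parallelogram has edges in at least three directions.
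\end{proof}

The second property concerns line integrals. Call $D:\R^d\to\R$ {\em admissible} if it is continuous and is affine on each chamber of a finite arrangement of hyperplanes with normals in $\Theta$. When we cross $H=\{x:\theta\cdot x=c\}$ in direction $\theta$, the gradient of $D$ jumps by $m_H\theta$. The {\em multiplicity} $m_H$ is a piecewise constant function on $H$.

The function $D$ is convex if and only if all multiplicities are nonnegative. We call $D$ {\em flat} if each $m_H$ is constant. A flat function is an affine function plus a finite sum of terms $m_H(\theta\cdot x-c)^+$.

For generic $v$ and almost every $x$, define the matrix
\[
M_v(D)(x)=\sum_H m_H(x_H)\,\frac{\theta_H\theta_H^{\top}}{|\theta_H\cdot v|},
\]
where $\theta_H\in\Theta$ is the normal of $H$ and $x_H$ is the point at which the line $x+\R v$ meets $H$. On a bounded set of points $x$, and for large $R$, this is the Jacobian of
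\[
x\mapsto\int_{-R}^R\nabla D(x+\alpha v)\,d\alpha.
\]
Indeed, the integral equals a constant minus $\sum_H\alpha_HJ_H$, where $x_H=x+\alpha_Hv$ and $J_H$ is the jump of $\nabla D$ at $x_H$ as $\alpha$ increases.

If $D$ is flat, then $M_v(D)$ is constant in $x$. The following converse is proved in Appendix A.

\begin{fact}\label{fact}
Let $D$ be admissible. If $M_v(D)$ is almost everywhere constant in $x$ for each $v$ in a nonempty open set of generic vectors, then $D$ is flat.
\end{fact}

\begin{prop}[Invariance]\label{prop:inv}
Suppose $s,t\in O$ differ only in agent $i$'s type and $v=s_i-t_i$ is generic. Then $M_v(U(s,\cdot))=M_v(U(t,\cdot))$ almost everywhere.
\end{prop}
\begin{proof}
Let $F_i=\nabla_iU$. For almost every $t$, the function $F_i(t,\cdot)$ equals $\nabla_iW_a(t)$ inside the region of $a$. By Proposition \ref{prop:weights}(a), its jump across each wall is normal to that wall. Hence its distributional Jacobian in $x$ is symmetric. In the sense of distributions,
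\[
(v\cdot\nabla_i)\nabla_xU=\nabla_x(v\cdot F_i)=(v\cdot\nabla_x)F_i.
\]
Let $G(t,x)=\int_{-R}^R\nabla_xU(t,x+\alpha v)\,d\alpha$. Since $v$ is generic, each line in direction $v$ contains finitely many ties. So $G$ is continuous, by dominated convergence.

Let $a^+$ and $a^-$ maximize and minimize $v\cdot a$ on $S$. Take $(t,x)$ in a bounded set and $R$ large. Integrating the last display gives
\[
(v\cdot\nabla_i)G(t,x)=F_i(t,x+Rv)-F_i(t,x-Rv)=\nabla_i(W_{a^+}-W_{a^-})(t).
\]
The right-hand side does not depend on $x$. Since $O$ is convex, $G(s,x)-G(t,x)$ does not depend on $x$ either. Now take Jacobians in $x$.
\end{proof}

\section{Linear Domains}

We first represent the induced welfare function. The next proposition covers both cases of Proposition \ref{prop:W}. Let $\Gamma$ be the set of integer combinations of differences of alternatives.

\begin{prop}[Representation]\label{prop:rep}
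On $O\times\R^d$ we have $U(t,x)=c(t)+V(t,x)$, for some function $c$ and some $V$ of the form (\ref{eq:V}). Every component is admissible as a function of $x$, and all jumps of its gradient lie in $\Gamma$.
\end{prop}
\begin{proof}

\head{Step 1: An open set with fixed cells.} Whether a subset of $S$ is the set of maximizers in (\ref{eq:W}) for some $x$ is a question about a linear system. After eliminating $x$, the answer depends only on the signs of finitely many linear forms in $(W_a(t))_{a\in S}$. Choose a profile at which as many of these forms as possible are nonzero. All signs are constant near it. So the cells are the same throughout some product $O'\subseteq O$ of open balls.

For an edge $e=[a,b]$, again write $\theta_e=a-b$ and $w_e=W_a-W_b$. By Proposition \ref{prop:weights}(a), on the convex set $O'$ the function $w_e$ depends only on $\theta_et$. Hence so does $\lambda_e$.

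Let $e,e'$ be nonparallel edges of a two-dimensional cell that is not a parallelogram. Then $\lambda_e=\lambda_{e'}$ almost everywhere on $O'$. But $(\theta_et,\theta_{e'}t)$ ranges over an open convex subset of $\R^n\times\R^n$, and each side of the equation depends on only one of the two coordinates. So both sides are constant.

Put an edge in {\em class} $\lambda$ if its weights equal $\lambda$ almost everywhere on $O'$. Put each remaining edge in class $\theta$, where $\theta\in\Theta$ is its direction. Then every two-dimensional cell either has all its edges in one class, or is a parallelogram whose opposite edges are in the same class.

\head{Step 2: Splitting $U$ on $O'$.} Fix $t\in O'$ and a class $q$. To the edge from $b$ to $a$ assign the affine function $w_e(t)+\theta_e\cdot x$ if the edge is in class $q$, and assign zero otherwise. These functions sum to zero around each two-dimensional cell. The sum telescopes if all edges are in one class, and opposite edges cancel in a parallelogram.

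The union of the cells of dimension at most two is simply connected. So, summing along a path of edges from a fixed vertex $a_0$ to a vertex $a$, we obtain an affine function $\ell^q_a(t,x)$ that does not depend on the path.

Define $U^q(t,x)=\ell^q_a(t,x)$ on the region of $a$. Across each wall, this function either has the same kink as $U$ or has none. It is therefore continuous and convex, and it equals $\max_a\ell^q_a(t,x)$. Also,
\[
U(t,x)=W_{a_0}(t)+a_0\cdot x+\sum_qU^q(t,x).
\]
For an edge of class $\lambda$, we have $w_e(t)+\theta_e\cdot x=\theta_e\cdot(\lambda t+x)+\mbox{constant}$ on $O'$. Hence $U^\lambda(t,x)=\Phi_\lambda(\lambda t+x)$ for an admissible polyhedral $\Phi_\lambda$ that does not depend on $t$. For a class $\theta$, all slopes of $U^\theta(t,\cdot)$ are multiples of $\theta$, so this function is flat.

From each $\Phi_\lambda$ subtract a flat function so that the least multiplicity on each hyperplane becomes zero. The result is still convex, and we keep the name $\Phi_\lambda$. For all $t\in O$ define
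\[
D(t,x)=U(t,x)-\sum_\lambda\Phi_\lambda(\lambda t+x).
\]
We have shown that $D(t,\cdot)$ is flat for $t\in O'$.

\head{Step 3: $D(t,\cdot)$ is flat for all $t\in O$.} Changing $t_i$ by $v$ translates $\Phi_\lambda(\lambda t+\cdot)$ along $v$, which does not affect $M_v$. So the invariance in Proposition \ref{prop:inv} also holds for $D$.

Write $O=\prod_iO_i$ and $O'=\prod_iO'_i$. Take $t\in O_1\times O'_2\times\cdots\times O'_n$. For each $s_1\in O'_1$ such that $v=s_1-t_1$ is generic, $M_v(D(t,\cdot))$ equals $M_v(D((s_1,t_{-1}),\cdot))$, which is constant. These vectors $v$ form a nonempty open set. By Fact \ref{fact}, $D(t,\cdot)$ is flat. Thus $O'_1$ can be replaced by $O_1$. Repeat the argument for agents $2,\ldots,n$.

\head{Step 4: The remainder is convex.} By Step 3 we can write
\[
D(t,x)=c_0(t)+\ell\cdot x+\sum_{\theta\in\Theta}\psi_\theta(t,\theta\cdot x).
\]
Here $\psi_\theta(t,\cdot)$ is piecewise linear, vanishes for very negative arguments, and has slope $L_\theta$ for large arguments. The difference $D(s,\cdot)-D(t,\cdot)$ is bounded, so $\ell$ and $L_\theta$ do not depend on $t$.

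Every kink of $D(t,\cdot)$ lies on a hyperplane that carries a kink of $U(t,\cdot)$ or of some $\Phi_\lambda(\lambda t+\cdot)$. So the breakpoints of $\psi_\theta(t,\cdot)$ are locally bounded in $t$, and its slopes belong to a finite set that does not depend on $t$.

Next, $\psi_\theta$ is locally Lipschitz in $t$. To see this, choose $z$ orthogonal to $\theta$ and to no other member of $\Theta$. For bounded $t,x,x'$ and large $R$, the other functions $\psi_\eta$ are on their outermost pieces at $x+Rz$ and $x'+Rz$. So $\psi_\theta(t,\theta\cdot x)-\psi_\theta(t,\theta\cdot x')$ differs from $D(t,x+Rz)-D(t,x'+Rz)$ by a term that does not depend on $t$. Now take $\theta\cdot x'$ very negative.

For $t$ outside finitely many hyperplanes, no hyperplane $H\subset\R^d$ carries kinks of two different functions $\Phi_\lambda(\lambda t+\cdot)$. By the normalization in Step 2, the constant multiplicity of $D(t,\cdot)$ on $H$ then equals the least multiplicity of $U(t,\cdot)$ on $H$. This is nonnegative. So $\psi_\theta(t,\cdot)$ is convex for these $t$, and by continuity for all $t\in O$.

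\head{Step 5: The remainder consists of binary rules.} Fix $\theta$. Let $0=\sigma_0<\cdots<\sigma_J=L_\theta$ be the slopes that $\psi_\theta(t,\cdot)$ takes for some $t$, and put $\mu_j=\sigma_j-\sigma_{j-1}$. By convexity,
\[
\psi_\theta(t,\tau)=\sum_{j=1}^J\mu_j\,(\tau+g_j(t))^+,\qquad g_1(t)\ge\cdots\ge g_J(t).
\]
Since $\sum_{k\le j}\mu_kg_k(t)=\min_\tau[\psi_\theta(t,\tau)-\sigma_j\tau]$, each $g_j$ is locally Lipschitz.

All summands of $U$ are now convex, so the hyperplane $\theta\cdot x+g_j(t)=0$ carries a wall of $U(t,\cdot)$. That is, $g_j(t)=w_e(t)/m$ for some edge $e$ at $t$ with $\theta_e=m\theta$. There are finitely many possible edges. So, for almost every $t$, we have $\nabla_ig_j(t)=\lambda_{e,i}(t)\theta$ for such an edge $e$ and all $i$. As $O$ is convex,
\[
g_j(s)-g_j(t)\le\max_i\,\theta\cdot(s_i-t_i)\qquad\forall~s,t\in O.
\]
It follows that
\[
h(\delta)=\inf_{t\in O}\big[g_j(t)+\max_i(\delta_i-\theta\cdot t_i)\big]
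\]
is finite, is an aggregator, and satisfies $h(\theta t)=g_j(t)$ on $O$. The term $\mu_j(\theta\cdot x+g_j(t))^+$ is thus the component of the binary rule with vector $\mu_j\theta$ and aggregator $\delta\mapsto\mu_jh(\delta/\mu_j)$.

Finally, absorb $\ell\cdot x$ into one of the $\Phi_\lambda$, adding a linear one if there is none. All gradient jumps in the construction were obtained from edge vectors by addition and subtraction, so they lie in $\Gamma$.
\end{proof}

Our main result follows.

\begin{theorem}\label{th:main}
On a linear domain, every implementable social choice function is decomposable on the whole domain. Conversely, every finite sum of affine maximizers and binary rules that takes values in $A$ is implementable, provided each summand breaks ties by a fixed order.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:U} and Proposition \ref{prop:rep}, $f(t)\in\partial_xU(t,0)=\partial_xV(t,0)$.

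For the converse, an affine maximizer with a fixed tie-breaking order is implemented by weighted Groves payments, with zero payments for agents of weight zero. A binary rule is monotone in each $\theta\cdot t_i$, so it is implemented by threshold payments. Values are linear in the alternative. Hence the sum of the payments implements the sum of the rules.
\end{proof}

We can now identify the linear domains on which Roberts' conclusion holds.

\begin{theorem}\label{th:par}
Suppose the domain is linear and $n\ge2$. The following are equivalent.
\begin{itemize}
\item[a)] Every implementable social choice function whose range does not lie on a line is an affine maximizer.
\item[b)] $A$ contains no parallelogram.
\end{itemize}
\end{theorem}
\begin{proof}
Section \ref{sec:ex} shows that (a) implies (b). Assume (b), and let $f$ be as in (a). Its range lies in $P$, so $\dim P\ge2$.

Any two edges of a subdivision of $P$ are then joined by a chain of edges in which consecutive ones share a two-dimensional cell. This holds within each full-dimensional cell, and adjacent such cells share an edge. No cell is a parallelogram. So, by Proposition \ref{prop:weights}(b), for almost every $t$ all edges at $t$ have the same weights $\lambda(t)$.

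Take the representation in Proposition \ref{prop:rep}. Each hyperplane that carries a kink of a component also carries a wall of $U(t,\cdot)$. We compare the gradients in $t$ of the positions of these hyperplanes, as in Step 5. For almost every $t$ we obtain two conclusions. Every non-affine $\Phi_\mu$ has $\mu=\lambda(t)$, and every binary component has $\nabla h_k(\theta_kt)=\lambda(t)$.

If some $\Phi_\mu$ is not affine, then $\lambda(t)$ is constant. Otherwise $P$ is a translate of the sum of the segments $[0,\theta_k]$, so some $\theta_k$ and $\theta_l$ are not parallel. Then $\lambda(t)$ is a function of $\theta_kt$ and also a function of $\theta_lt$. These two vectors vary independently, so $\lambda(t)$ is again constant. Call its value $\lambda$.

Hence $h_k(\delta)=\lambda\cdot\delta+\mbox{constant}$ for every $k$. Up to a function of $t$, we get $V(t,x)=\Phi(\lambda t+x)$ with $\Phi$ polyhedral. So $f(t)\in\partial\Phi(\lambda t)$ for all $t$.
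\end{proof}

\subsection{Discussions}

\noindent{\sc Two dimensions suffice.} The unit vectors contain no parallelogram and no three collinear points. So Theorem \ref{th:par} contains Roberts' theorem. Points $(z,z^2)$ on a parabola have the same two properties. Each property can fail only where one of finitely many polynomials in the attributes vanishes, and the parabola shows that none of these polynomials is identically zero. This proves the following.

\begin{cor}
Let there be $m\ge3$ alternatives and $n\ge2$ agents, and let $2\le d\le m$. For almost every $d$-dimensional subspace of $\R^m$, the following holds when this subspace is the type space of every agent. Every implementable social choice function with at least three alternatives in its range is an affine maximizer.
\end{cor}

\head{Non-imposition can remove parallelograms.} The slopes of a sum of polyhedral functions span the Minkowski sum of their slope polytopes. So $P$, which is the convex hull of the range of $f$, is the sum of the polytopes of the components. A polytope is {\em indecomposable} if each of its Minkowski summands is a point or a scaled translate of it.

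\begin{cor}\label{cor:ind}
Let $A$ be the vertex set of an indecomposable polytope of dimension at least two. On the linear domain, every implementable $f$ with range $A$ is an affine maximizer.
\end{cor}
\begin{proof}
A segment is not a summand of $P=\conv A$, so there are no binary components. The nonconstant components have polytopes that are translates of $\alpha_\lambda P$, where $\alpha_\lambda>0$ and $\sum_\lambda\alpha_\lambda=1$. Away from ties, $f(t)=\sum_\lambda\alpha_\lambda y_\lambda(t)$, where $y_\lambda(t)\in P$ depends only on $\lambda t$ and equals each vertex of $P$ on some open set.

Suppose two weight vectors $\lambda\ne\mu$ occur. Then $\lambda t$ and $\mu t$ vary independently, so $y_\lambda(t)\ne y_\mu(t)$ at some profile without ties. There $f(t)$ is not a vertex, which is a contradiction.
\end{proof}

For example, suppose exactly $k$ of $d\ge3$ projects must be chosen, where $0<k<d$, and values are additive. All two-dimensional faces of $\conv A$ are triangles, and every such polytope is indecomposable \cite{S}. So Corollary \ref{cor:ind} applies, although $A$ contains parallelograms when $2\le k\le d-2$.

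\head{Independent projects.} The next result extends the characterization in \cite{CKV} to any number of agents, without decisiveness.

\begin{cor}
Let $A\subseteq\{0,1\}^d$, and let $f$ be implementable on the linear domain. The projects on which $f$ is not constant can be partitioned into groups with the following property. Up to ties, each group is decided, from the values for that group alone, by an affine maximizer or by a binary rule between two complementary decisions.
\end{cor}
\begin{proof}
In each coordinate, the widths of the components' polytopes add up to the width of $P$, which is at most one. These widths are integers because $\Gamma\subseteq\mathbb Z^d$. So each coordinate varies in at most one component.
\end{proof}

\head{Auctions with three or more bidders are not covered.} We need the valuations of all agents to span the same space, up to constants. This holds when two agents divide all of a set of items and have additive or general valuations. It fails with three bidders, since each is indifferent to how the other two divide their items. The common shift in Lemma \ref{lem:U} is then unavailable.

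\section{Open and Convex Domains}

The proof above did not need an unbounded domain.

\begin{theorem}\label{th:local}
On an open domain, every implementable social choice function is decomposable on a neighborhood of each profile.
\end{theorem}
\begin{proof}
Restrict $f$ to a product of balls around the profile, and apply Lemma \ref{lem:U} and Propositions \ref{prop:W} and \ref{prop:rep}.
\end{proof}

The local decompositions can be joined. The price is that the terms depending on pairwise differences need no longer be monotone.

\begin{theorem}\label{th:convex}
Let $f$ be implementable on a convex domain $T$. Let $T'$ be a bounded convex domain whose closure lies in $T$. There are affine maximizers $g_1,\ldots,g_L$ and functions $\gamma_\theta:\R^n\to\R$ such that
\[
f(t)=\sum_{l=1}^Lg_l(t)+\sum_{\theta\in\Theta}\gamma_\theta(\theta\cdot t_1,\ldots,\theta\cdot t_n)\,\theta\qquad\mbox{for almost every }t\in T'.
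\]
\end{theorem}
\begin{proof}
Cover the closure of $T'$ by finitely many open sets $O^\alpha$ with decompositions from Proposition \ref{prop:rep}. Let $\Lambda$ contain all the weights that occur. Denote the polyhedral components by $\Phi^\alpha_\lambda$, with $\Phi^\alpha_\lambda=0$ if $\lambda$ is not used on $O^\alpha$. Let $\mathcal H$ be the finite set of hyperplanes that carry their kinks.

\head{Step 1: Comparing two decompositions.} Let $t\in O^\alpha\cap O^\beta$. Choose $s$ close to $t$ so that translates $H-\lambda s$, $H\in\mathcal H$, belonging to different $\lambda$ never coincide. Both decompositions give $f(s+x)$ for almost every $x$ in a ball around $0$, whose radius can be fixed before $s$ is chosen. Binary components are flat in $x$. Comparing multiplicities, we find that $\Phi^\alpha_\lambda-\Phi^\beta_\lambda$ agrees with a flat function near $\lambda t$.

\head{Step 2: Joining the affine maximizers.} Fix $\lambda$, and let $Y=\{\lambda t:t\in T'\}$. This set is open and convex. For $y\in Y$, the set $\{t\in T':\lambda t=y\}$ is connected. By Step 1, all $\Phi^\alpha_\lambda$ for which $O^\alpha$ meets this set agree near $y$, up to flat functions.

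So, on each convex set $H\cap Y$, the local multiplicities agree up to additive constants. They therefore patch to a function $m_H$ on $H\cap Y$. It is constant on the cells of $\mathcal H$, and we add a constant to make it nonnegative.

Near each point of $Y$, the $m_H$ are the multiplicities of some $\Phi^\alpha_\lambda$ plus a flat function. Multiplicities determine a function up to an affine term, and $Y$ is simply connected. So they are the multiplicities of a single function $\Phi_\lambda$ on $Y$. This function is convex and has finitely many pieces, so it is polyhedral.

\head{Step 3: Joining the remaining terms.} By construction, $f(t)-\sum_\lambda\nabla\Phi_\lambda(\lambda t)$ is locally, almost everywhere, a constant plus $\sum_\theta\gamma_\theta(\theta t)\theta$. Each local $\gamma_\theta$ takes finitely many values.

We claim that these local functions are unique up to constants. Suppose such a sum is constant on a convex open set. Fix $\theta$ and $w\in\R^n$. For each $\eta\in\Theta\setminus\{\theta\}$, choose $z$ with $\eta\cdot z=0$ and $\theta\cdot z=1$. Distributional differentiation in the direction $(w_1z,\ldots,w_nz)$ removes the $\eta$-term, and it acts on $\gamma_\theta$ as $w\cdot\nabla$. One more such derivative, with any $z$ satisfying $\theta\cdot z=1$, removes the constant. Hence $(w\cdot\nabla)^{|\Theta|}\gamma_\theta=0$ for every $w$. So $\gamma_\theta$ is a polynomial, and it is constant because it takes finitely many values.

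As $T'$ is convex, the local functions patch, after adding constants, to one function on $T'$ for each $\theta$. Its derivative vanishes in every direction that preserves $\theta t$, so it is a function of $\theta t$. The remaining constant is itself an affine maximizer.
\end{proof}

The bounded-domain example of Meyer-ter-Vehn and Moldovanu, reproduced as Example 1 in \cite{MS}, shows the role of the functions $\gamma_\theta$. Identify its three alternatives $a,b,c$ with unit vectors, and put $\delta_i=t_i\cdot(c-b)$. Up to ties, that rule is an affine maximizer plus
\[
(c-b)\,{\bf 1}\big[\delta_1\ge\tfrac12,~\delta_2\le-\tfrac12,~\delta_1+\delta_2<0\big].
\]

Theorem \ref{th:convex} gives a necessary form. A rule of this form is implementable exactly when it also satisfies (\ref{eq:mon}), by \cite{SY}.

\section{Conclusion}

When the agents' valuations span a common linear space, implementable rules are built from two kinds of components, affine maximizers and binary rules. On a linear domain this describes all implementable rules up to ties, and Roberts' conclusion fails only in the presence of a parallelogram. On other open domains the description holds locally.

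We have not treated agents whose valuations span different spaces. That case includes auctions with three or more bidders, and it remains open.

\section*{Appendix A}

\noindent{\sc Proof of Fact \ref{fact}}

\begin{proof}
If $d=1$, every admissible function is flat. Let $d\ge2$, and suppose $D$ is not flat. Take a finite arrangement on whose chambers $D$ is affine. Some hyperplane has different multiplicities on two adjacent cells. Let $Q$ be the cell of dimension $d-2$ that separates them, and let $q$ be a point in its relative interior.

For almost every generic $v$, the line $q+\R v$ meets the $(d-2)$-dimensional intersections of the arrangement only at $q$. Move this line slightly to either side of the hyperplane spanned by $Q$ and $v$. The crossings away from $q$ keep their multiplicities. Each hyperplane containing $Q$ is crossed on one side of $Q$ in the first position and on the other side in the second. So the two values of $M_v(D)$ differ by
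\[
\sum_{\theta\in\Theta}c_\theta\,\frac{\theta\theta^{\top}}{\theta\cdot v}.
\]
Here $c_\theta$ is, up to sign, the change in multiplicity across $Q$ on the hyperplane with normal $\theta$. It is zero if no such hyperplane contains $Q$. The signs are constant for $v$ in a small ball of generic vectors, and some $c_\theta$ is nonzero.

By hypothesis, this rational function of $v$ vanishes almost everywhere on such a ball. So it vanishes identically. Multiply it by $\theta\cdot v$, and evaluate at a vector orthogonal to $\theta$ and to no other member of $\Theta$. This gives $c_\theta=0$ for every $\theta$, which is a contradiction.
\end{proof}

\end{document}
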